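\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Distance between spaces of quadratic differentials]{Distance between spaces of quadratic differentials and geometry of Riemann surfaces}
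\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Royden and Markovic, a non-exceptional Riemann surface $X$ is determined by the Banach space $Q(X)$ of its integrable holomorphic quadratic differentials. Fletcher and Markovic asked what remains of this when two such spaces are only almost isometric. We prove that $Q(X)$ and $Q(Y)$ are close in the Banach-Mazur distance if and only if $X$ and $Y$ are quasiconformally close, uniformly over all topological types, finite or infinite, given a lower bound for the systole of $X$. Without such a bound the surfaces need not even be homeomorphic. The method also applies to nonlinear maps. In particular, every isometry between Teichm\"uller spaces of non-exceptional surfaces is geometric, with no assumption of holomorphy or finite dimensionality.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with how tightly three objects are tied together: a hyperbolic Riemann surface $X$, the Banach space $Q(X)$ of integrable holomorphic quadratic differentials on $X$, and the Teichm\"uller space $T(X)$, whose tangent space at the base point is $Q(X)^*$. The basic theory can be found in \cite{Gar,Hub,Kra}.

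\subsection{Background on the isometry problem}
A surface is \emph{exceptional} if it has finite analytic type $(g,n)$ with $2g+n\le4$. Royden \cite{Roy} proved that a complex linear isometry between the spaces $Q(X)$ and $Q(Y)$ of closed non-exceptional surfaces comes from a conformal map, and used this to find the isometries of Teichm\"uller space. The linear theorem was extended to finite type by Earle and Kra \cite{EK}, to wider classes by Earle and Gardiner \cite{EG} and Lakic \cite{Lak}, and finally to all non-exceptional surfaces by Markovic \cite{Mar}. Markovic deduced that biholomorphic maps between their Teichm\"uller spaces are induced by quasiconformal maps.

Isomorphisms carry almost no information. Fletcher \cite{Fle} showed that $Q(X)$ is isomorphic to $\ell^1$ whenever it is infinite dimensional, so that all infinite dimensional Teichm\"uller spaces are locally bi-Lipschitz equivalent. The open problems in the survey of Fletcher and Markovic \cite{FM} address the gap between these two results. In our words, the question is this: \emph{if $Q(X)$ and $Q(Y)$ are almost isometric, must $X$ and $Y$ be homeomorphic, or even quasiconformally equivalent?} On a compact part of one finite dimensional moduli space, stability follows from the exact theorem by compactness. We know of no earlier result that is uniform in the genus or that covers surfaces of infinite type.

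\subsection{What this paper does}
Our answer to the question shares its theme with the work of Ofek, Pandey and Shalit \cite{OPS}. They turned a rigidity theorem for finite dimensional quotients of the Drury-Arveson space into a comparison between a Banach-Mazur distance and a geometric distance, and carried the comparison through the kernel functions. After a point is moved to the origin by an automorphism, nearby geometries are seen to have nearby kernels. Conversely, an almost isometry that takes point evaluations to multiples of point evaluations yields an almost congruence. An earlier comparison of this kind, for uniform algebras on finite bordered surfaces, is due to Rochberg \cite{Ro73,Ro86}.

Both halves of this scheme have analogues for $Q(X)$. However, in \cite{OPS} respect for point evaluations is either part of the definition of an isomorphism or a consequence of multiplicativity, whereas our maps are arbitrary and may be nonlinear. Our main task is to show that they nevertheless respect point evaluations in the limit. We use Markovic's theorem in doing so, and do not reprove it.

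\subsection{Main results}
Let $\sys(X)$ be the infimum of the lengths of closed geodesics on $X$. Let $\rho_{qc}(X,Y)$ be the infimum of $\log K$ over $K$-quasiconformal maps of $X$ onto $Y$, and let $\rho_{BM}(X,Y)$ be the logarithmic Banach-Mazur distance between $Q(X)$ and $Q(Y)$. One always has $\rho_{BM}\le C\rho_{qc}$ with an absolute constant (Proposition \ref{prop:easy}). Our principal result, Theorem \ref{thm:main}, is the converse: for all $s,\delta>0$ there is $\varepsilon>0$ such that, for all non-exceptional $X$ and $Y$,
\[
\sys(X)\ge s\quad\text{and}\quad\rho_{BM}(X,Y)<\varepsilon\qquad\Longrightarrow\qquad\rho_{qc}(X,Y)<\delta .
\]
Cusps, ideal boundary and infinite genus are all allowed. Example \ref{ex:pinch} shows that no $\varepsilon$ independent of $s$ forces even a homeomorphism. Our proof does not give an explicit value of $\varepsilon$.

Up to orientation, the same conclusion follows from an almost isometric homeomorphism between arbitrarily small neighborhoods of the base points of $T(X)$ and $T(Y)$. For globally defined maps and surfaces of positive systole, an absolute constant then suffices for quasiconformal equivalence (Corollary \ref{cor:global}). Finally, Theorem \ref{thm:isom} extends Royden's description of the isometries of Teichm\"uller space to all non-exceptional surfaces, with no condition on the systole. In this generality we know of it previously only for biholomorphic maps \cite{Mar}.

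\section{Preliminaries}

\subsection{Hyperbolic surfaces}
Every surface is of the form $X=\bD/\Gamma$ and carries the complete metric of curvature $-1$, with distance $d$, balls $B(x,R)$ and injectivity radius $\inj$. We write $\overline X$ for the mirror image. By Gauss-Bonnet, $X$ is exceptional if $\area(X)\le4\pi$, and otherwise $\area(X)\ge6\pi$.

For $0<t\le1$, each cusp has a neighborhood $H(t)=\{0<|w|<e^{-2\pi/t}\}$ of area $t$, bounded by a horocycle of length $t$. These are disjoint for different cusps. Let $X(t)$ be the complement of their union. It is connected, and $\inj\le t/2$ outside it. If $\sys(X)\ge s$, then essential loops shorter than $s$ are parabolic, whence
\[
\inj\ge\eta(s,t):=\min\{s/2,\operatorname{arsinh}(t/2)\}\quad\text{on }X(t).
\]

\subsection{Kernel functions and point evaluations}
Let $L^1(X)$ be the space of measurable quadratic differentials with finite \emph{mass} $\|\phi\|=\int_X|\phi|$. We identify differentials with their lifts to $\bD$. The Poincar\'e series $\Theta\psi=\sum_{\gamma\in\Gamma}\gamma^*\psi$ is a contraction $L^1(\bD)\to L^1(X)$ that preserves holomorphy. Let $F$ be a fundamental domain and $da$ the Euclidean area element. The Bergman projection of $L^1(X)$ onto $Q(X)$ is
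\begin{equation}\label{eq:P}
P_X\phi=\int_F\phi(w)\,\Theta\kappa_w\,da(w),\qquad \kappa_w=\frac3\pi\,\frac{(1-|w|^2)^2}{(1-z\overline w)^4}\,dz^2 ;
\end{equation}
see \cite[Chapter III]{Kra}. In particular $\Theta Q(\bD)=Q(X)$. The kernel function $\kappa_w$ is the pullback of $\kappa_0$ by an automorphism taking $w$ to $0$. Therefore $\|P_X\|\le3$, and if $\phi$ vanishes off a set $E$, then
\begin{equation}\label{eq:tail}
\int_{\{d(\cdot,E)\ge R\}}|P_X\phi|\le3\cosh^{-2}(R/2)\,\|\phi\| .
\end{equation}
If $q\in Q(X)$, then $wq(w)$ is holomorphic across a cusp, so the means of $|wq(w)|$ over circles increase with the radius. This gives
\begin{equation}\label{eq:cusp}
\int_{H(t)}|q|\le e^{2\pi-2\pi/t}\int_{H(1)}|q| .
\end{equation}

For $x\in X$, let $e_x\in Q(X)^*$ be evaluation on a unit tangent vector at $x$. The circle $\bT e_x$ of its unimodular multiples does not depend on the vector. By the mean value property, $|e_x(q)|\le C\int_{B(x,1)}|q|$, where $C$ depends only on a lower bound for $\inj(x)$.

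\begin{lemma}\label{lem:sep}
If $X$ is non-exceptional and $a\ne b$, then $e_a$ and $e_b$ are linearly independent.
\end{lemma}

\begin{proof}
Suppose that a nontrivial combination $\xi=c_ae_a+c_be_b$ vanishes on $Q(X)$. We may apply $\xi$ to any differential that is holomorphic near $a$ and $b$. For $z\in\bD$ put $\phi_z=d\zeta^2/(\zeta-z)$ and $v(z)=\xi(\Theta\phi_z)$. Writing out the series shows that $v$ is meromorphic, with simple poles exactly over those of $a,b$ whose coefficient is nonzero. In particular $v\not\equiv0$.

Since $\xi\circ\Theta$ vanishes on $Q(\bD)$, comparison of residues gives $\xi(\Theta\gamma^*\phi_{\gamma z})=\gamma'(z)v(z)$ for every $\gamma\in\Aut(\bD)$. Taking $\gamma\in\Gamma$, we see that $v$ is a vector field on $X$. Taking $\gamma$ with $\gamma z=0$, we see that its hyperbolic length is $u=2|\xi(\Theta\gamma^*\phi_0)|$. When the image of $z$ leaves the compact subsets of $X$, the mass of $\Theta\gamma^*\phi_0$ near $a$ and $b$ tends to $0$. Thus $u$ vanishes at infinity.

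For a regular value $c>0$, the set $\Omega=\{u>c\}$, poles included, is relatively compact. On $\Omega$ the Laplacian of $\log u$ is hyperbolic area minus $2\pi$ times the point masses at the poles. The outward normal derivative on $\partial\Omega$ is nonpositive. Green's formula gives $\area(\Omega)\le4\pi$, and letting $c\to0$ shows that $X$ is exceptional.
\end{proof}

\subsection{Some facts about isometries}

\begin{theorem}[Markovic \cite{Mar}]\label{thm:M}
Let $X$ and $Y$ be non-exceptional. Every complex linear isometry of $Q(Y)$ onto $Q(X)$ has the form $\theta\alpha^*$, where $|\theta|=1$ and $\alpha:X\to Y$ is a conformal bijection. Every biholomorphic map of $T(X)$ onto $T(Y)$ is induced by a quasiconformal homeomorphism between $X$ and $Y$.
\end{theorem}

Replacing $Y$ by $\overline Y$, we see that conjugate linear isometries have the form $q\mapsto\theta\,\overline{\alpha^*q}$ with $\alpha$ anticonformal.

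\begin{lemma}\label{lem:real}
If $X$ and $Y$ are non-exceptional, then every real linear isometry $V$ of $Q(Y)$ onto $Q(X)$ is complex linear or conjugate linear.
\end{lemma}

\begin{proof}
We must show that $J=ViV^{-1}$ equals $\pm i$. The bounded real linear operators on $Q(X)$ that generate groups of isometries form a real vector space, by the Lie product formula. This space contains $J$ and $iJi^{-1}$, hence the complex linear part $J_1$ and the conjugate linear part $J_2$ of $J$.

Write $e^{tJ_1}=\theta_t\alpha_t^*$. By Lemma \ref{lem:sep}, an automorphism $\alpha$ for which $\alpha^*$ is scalar is the identity. So $t\mapsto\alpha_t$ is a homomorphism, and its kernel $N$ is closed. If $\Aut(X)$ is countable, then $N$ has countable index, so $N=\bR$. Otherwise $X$ is the disc, the punctured disc or an annulus $\{r<|z|<1\}$. In that case any $\alpha\ne\mathrm{id}$ moves a point $\zeta$ of the unit circle. Normalized multiples of $(z-R\zeta)^{-4}dz^2$ concentrate at $\zeta$ as $R\downarrow1$, so $\|\theta\alpha^*-I\|=2$. Norm continuity again gives $N=\bR$.

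Thus $J_1=ic$ with $c\in[-1,1]$, and $J^2=-I$ gives $J_2^2=-b^2I$, where $b=\sqrt{1-c^2}$. If $b=0$, then $e^{tJ_2}=I+tJ_2$ is bounded in $t$, so $J_2=0$ and we are done. If $b>0$, then $J_2/b=e^{\pi J_2/2b}$ is a conjugate linear isometry $q\mapsto\theta\,\overline{\beta^*q}$ with square $-I$. But its square is $(\beta\circ\beta)^*$, which equals $I$ if it is scalar. This is a contradiction.
\end{proof}

The next lemma is a quantitative form of the reflection proof of the Mazur-Ulam theorem \cite{Vai}; compare \cite{Gev}.

\begin{lemma}\label{lem:mid}
Let $f$ be a bijection between subsets of normed spaces such that $f$ and $f^{-1}$ are $e^{\varepsilon}$-Lipschitz, where $0<\varepsilon\le1/2$. Let $L=\|a-b\|$, and suppose that the domain and the range contain the balls of radius $10L$ about $a$ and $f(a)$. Then
\[
\Big\|f\Big(\frac{a+b}2\Big)-\frac{f(a)+f(b)}2\Big\|\le20\varepsilon L .
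\]
\end{lemma}

\begin{proof}
Let $\psi$ and $\psi'$ be the point reflections in $z=(a+b)/2$ and $z'=(f(a)+f(b))/2$. The map $g=\psi f^{-1}\psi'f$ fixes $a$, changes distances by a factor at most $e^{2\varepsilon}$, and satisfies $\psi g\psi=g^{-1}$. Let $N$ be the power of $2$ with $1/4<N\varepsilon\le1/2$. By induction, $g^kz$ is defined and lies within $eL/2$ of $a$ for $|k|\le N$. Put $d_k=\|g^kz-z\|$. Since $g^{-k}z=\psi g^kz$, we have
\[
d_{2k}\ge e^{-2k\varepsilon}\|g^kz-g^{-k}z\|=2e^{-2k\varepsilon}d_k\qquad(2k\le N).
\]
Hence $Nd_1/e\le d_N\le2L$. Finally, $d_1=\|f^{-1}\psi'fz-z\|\ge2e^{-\varepsilon}\|f(z)-z'\|$.
\end{proof}

\subsection{The Teichm\"uller metric}\label{subsec:teich}
The Bers projection $\Phi$ maps the unit ball of Beltrami coefficients on $X$ holomorphically onto $T(X)$, realized as a domain in a Banach space. It has local holomorphic sections. The Teichm\"uller metric is the length metric of the norms
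\[
\|v\|_p=\inf\big\{\|\nu/(1-|\mu|^2)\|_\infty: D\Phi(\mu)\nu=v\big\},\qquad\Phi(\mu)=p,
\]
and the tangent space with this norm is $Q(X_p)^*$, where $X_p$ is the surface represented by $p$; see \cite{EE,OB,Gar}.

These norms are locally Lipschitz in $p$. Indeed, let $\mu(p)$ be a local section and $A_p=D\Phi(\mu(p))$. If $A_p\nu=v$, then $A_{p'}$ maps $\nu+D\mu(p')(A_p-A_{p'})\nu$ to $v$. Consequently, for small $L$, \emph{on the $\|\cdot\|_p$-ball of radius $L$ about $p$, the Teichm\"uller distance and the $\|\cdot\|_p$-distance agree up to a factor $e^{CL}$}, with $C$ locally uniform in $p$.

\section{Distances between surfaces and between their spaces}

In this section we define four distances and prove the easy inequalities between them. The \emph{distortion} of a bijection $f$ between metric spaces is $\log(\Lip(f)\Lip(f^{-1}))$, and $\inf\emptyset=\infty$.

\begin{definition}
Let $\rho_{qc}(X,Y)$ be the infimum of $\log K$ over $K$-quasiconformal homeomorphisms $X\to Y$. Define the following infima of distortions:
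\begin{enumerate}
\item $\rho_{Lip}(X,Y)$, over orientation preserving diffeomorphisms $X\to Y$;
\item $\rho_{BM}(X,Y)$, over complex linear isomorphisms $Q(X)\to Q(Y)$;
\item $\rho_{loc}(X,Y)$, over base point preserving homeomorphisms between neighborhoods of the base points of $T(X)$ and $T(Y)$.
\end{enumerate}
\end{definition}

Clearly $\rho_{qc}\le\rho_{Lip}$. Taking adjoints and using Subsection \ref{subsec:teich}, we get $\rho_{loc}\le\rho_{BM}$. The next inequality is a uniform version of the known continuity of the Teichm\"uller norm. We prove it by comparing kernel functions; cf.\ \cite[Proposition 5.1]{OPS}.

\begin{proposition}\label{prop:easy}
There is an absolute constant $C$ such that $\rho_{BM}(X,Y)\le C\rho_{qc}(X,Y)$.
\end{proposition}

\begin{proof}
A $K$-quasiconformal map is a composition of $N$ maps of dilatation $K^{1/N}$. So it suffices to treat $h:Y\to X$ with $k=\|\mu_h\|_\infty$ below an absolute constant. Put $h^\#\phi=(\phi\circ h)h_z^2$. The Jacobian of $h$ is $|h_z|^2(1-|\mu_h|^2)$, so $\|h^\#\|\le(1-k^2)^{-1}$ on $L^1$. Also, $h^\#(h^{-1})^\#$ is multiplication by $(1-|\mu_h|^2)^{-2}$, and similarly in the other order.

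Suppose first that $X=Y=\bD$ and that $h$ fixes $0$ and $1$. Reflection, holomorphic dependence on the Beltrami coefficient and the Schwarz lemma give $|h(z)-z|\le Ck$. On the unit circle, therefore, $\re(\overline zh)=1-|h-z|^2/2\ge1-Ck^2$. By Stokes' theorem,
\[
\int_\bD|h_z-1|^2\,da\le\frac{\pi}{1-k^2}+\pi-\re\int_0^{2\pi}e^{-it}h(e^{it})\,dt\le Ck^2 .
\]
Thus $\|h^\#\kappa_0-\kappa_0\|\le Ck$. Composing with automorphisms removes the normalization: $h^\#\kappa_w$ is always within $Ck$ of a multiple of $\kappa_{h^{-1}(w)}$.

In general, apply this to a lift of $h$. Pullback commutes with Poincar\'e series, so \eqref{eq:P} gives $\|(I-P_Y)h^\#q\|\le Ck\|q\|$ for $q\in Q(X)$. The same holds for $h^{-1}$. Hence the operators $P_Yh^\#$ and $P_X(h^{-1})^\#$ between $Q(X)$ and $Q(Y)$ have norm at most $1+Ck$, and both of their products are within $Ck$ of the identity.
\end{proof}

\section{Limits of surfaces and of spaces of quadratic differentials}

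In this section we show that the pointed limits of a sequence of surfaces can be recognized inside a single Banach space. Fix a free ultrafilter on the positive integers. The symbol $\lim$ and the words ``almost all'' refer to it.

For a sequence $(X_n)$, let $\cQ_X$ and $\cB_X$ be the ultraproducts of the spaces $Q(X_n)$ and $Q(X_n)^*$. The pairing $\lim m_n(q_n)$ makes $\cQ_X$ a norming subspace of $\cB_X^*$. By the Hahn-Banach theorem, its unit ball is weak-$*$ dense in the unit ball of $\cB_X^*$.

Call a sequence $x=(x_n)$ of points $x_n\in X_n$ \emph{thick} if $\lim\inj(x_n)>0$. It defines an element $e_x=(e_{x_n})$ of $\cB_X$. Choose coverings $\pi_n:\bD\to X_n$ with $\pi_n(0)=x_n$ and groups $\Gamma_n$. We use the standard facts on geometric convergence \cite[Chapter E]{BP}. The limits in $\Aut(\bD)$ of elements $\gamma_n\in\Gamma_n$ form a torsion free Fuchsian group $\Gamma$, and $(X_n,x_n)$ converges, smoothly on bounded sets, to $X^x=\bD/\Gamma$. Points of $X^x$ are represented by sequences at bounded distance from $x$, two sequences being identified if their distance has limit $0$. Distances, injectivity radii and areas of balls pass to the limit.

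An \emph{$L$-projection} is a real linear projection $\Pi$ such that $\|\lambda\|=\|\Pi\lambda\|+\|\lambda-\Pi\lambda\|$ for all $\lambda$. Any two $L$-projections commute \cite[Theorem I.1.10]{HWW}. We call $\Pi$ \emph{minimal} if the only $L$-projections on its range are $0$ and $I$.

\begin{lemma}\label{lem:L}
For every thick $x$ there are a complex linear isometry $j_x:Q(X^x)\to\cQ_X$ and a minimal complex linear $L$-projection $\Pi_x$ of $\cB_X^*$ onto its range, such that
\begin{equation}\label{eq:ev}
\lambda(e_z)=e_z(p)\qquad\text{whenever } z\in X^x\text{ and }\Pi_x\lambda=j_xp .
\end{equation}
The range consists of those $(q_n)$ that are \emph{tight at $x$}, in the sense that $\lim\int_{X_n\setminus B(x_n,R)}|q_n|$ tends to $0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
For $z\in\bD$, let $E_z\in\cB_X$ be evaluation of the lifts at $z$. For $\lambda\in\cB_X^*$ put $\Lambda\lambda(z)=\lambda(E_z)$. If $q=(q_n)\in\cQ_X$, then the lifts of $q_n$ form a normal family and converge locally uniformly to $\Lambda q$. So $\Lambda q$ is a holomorphic differential on $X^x$, and
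\[
\lim\int_{B(x_n,R)}|q_n|=\int_{B(x,R)}|\Lambda q|\qquad\text{for all }R .
\]
Thus $\Lambda:\cQ_X\to Q(X^x)$ is contractive, and isometric on tight sequences.

For $\psi\in Q(\bD)$, the Poincar\'e series $\Theta_n\psi$ with respect to $\Gamma_n$ form a tight sequence, because their mass outside $B(x_n,R)$ is at most that of $\psi$ outside $B(0,R)$. Moreover $\Lambda(\Theta_n\psi)=\Theta\psi$. Indeed, on a fixed small disc the terms with $d(0,\gamma0)$ bounded converge one by one, while the others have uniformly small total mass. As $\Theta$ is onto, $\Lambda$ maps the tight sequences onto $Q(X^x)$. Let $j=j_x$ be the inverse of this restriction. For $q\in\cQ_X$, the sequence $q-j\Lambda q$ has no mass in the limit on any $B(x_n,R)$. Hence
\begin{equation}\label{eq:split}
\|q-jp\|=\|\Lambda q-p\|+\|q\|-\|\Lambda q\|,\qquad p\in Q(X^x).
\end{equation}

Given $\lambda\in\cB_X^*$, take a net $q^\beta\in\cQ_X$ with $\|q^\beta\|\le\|\lambda\|$ converging weak-$*$ to $\lambda$. Then $\Lambda q^\beta\to p:=\Lambda\lambda$ pointwise, hence locally uniformly. So $p\in Q(X^x)$. Also $\|\Lambda q^\beta\|-\|\Lambda q^\beta-p\|\to\|p\|$, since the integrands are dominated by $|p|$ and converge locally uniformly. Now \eqref{eq:split} gives $\|\lambda-jp\|\le\|\lambda\|-\|p\|$. Therefore $\Pi_x=j\Lambda$ is an $L$-projection, and \eqref{eq:ev} holds by construction.

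Finally, let $p$ and $p'$ lie in the range and in the kernel of an $L$-projection on $Q(X^x)$. Then $\|p\pm p'\|=\|p\|+\|p'\|$. This forces $pp'=0$, so one of them vanishes identically.
\end{proof}

For a real linear map $U$ we define the adjoint by $\re(U^*\lambda)(m)=\re\lambda(Um)$.

\begin{lemma}\label{lem:match}
Let $U:\cB\to\cB'$ be a surjective real linear isometry, and let $\Pi,\Pi'$ be minimal complex linear $L$-projections on the duals of $\cB,\cB'$. Suppose that $m\in\cB$ is annihilated by the kernel of $\Pi$, and that $Um$ is not annihilated by the range of $\Pi'$. Then $U^*\Pi'=\Pi U^*$.
\end{lemma}

\begin{proof}
Put $\Pi''=U^*\Pi'(U^*)^{-1}$. Some element of its range does not annihilate $m$, so $\Pi\Pi''\ne0$. Since $\Pi$ and $\Pi''$ commute, each restricts to a nonzero $L$-projection on the range of the other. By minimality, $\Pi=\Pi\Pi''=\Pi''$.
\end{proof}

\begin{lemma}\label{lem:thick}
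Suppose that the $X_n$ are non-exceptional and that $\sys(X_n)\ge s>0$.
\begin{enumerate}
\item Every $X^x$ is non-exceptional.
\item If $x,x'$ are thick, then $e_x\ne0$, and $\bT e_x=\bT e_{x'}$ only if $\lim d(x_n,x_n')=0$.
\item No nonzero $m\in\cB_X$ is annihilated by the ranges of all the $\Pi_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $\area(X^x)\le4\pi$. For large $R$, any point of $X^x$ at distance $R$ from $x$ has $\inj<\eta(s,1/4)$. So for almost all $n$ the connected set $X_n(1/4)$ misses the boundary of $B(x_n,R)$. It meets this ball if $R$ is large, since $x$ is thick, and so lies inside it. But $\area(X_n)\le\frac43\area(X_n(1/4))$. Thus $\lim\area(X_n)\le16\pi/3<6\pi$, a contradiction.

(2) By (1), Lemma \ref{lem:sep} and \eqref{eq:ev}, $e_x$ is nonzero on some sequence tight at $x$. If $\lim d(x_n,x_n')=\infty$, then $e_{x'}$ vanishes on all such sequences. Otherwise $x'$ is a point of $X^x$, and Lemma \ref{lem:sep} applies.

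(3) Write $m=(m_n)$, and choose unit vectors $q_n$ with $|m_n(q_n)|\ge\frac34\|m_n\|$. By \eqref{eq:cusp}, and since $3e^{-2\pi}<1/4$,
\[
\big|m_n\big(P_{X_n}(1_{X_n(1/2)}\,q_n)\big)\big|\ge\tfrac12\|m_n\| .
\]
Split $X_n(1/2)$ into countably many Borel sets of diameter at most $1$. For one of them, the normalized restriction $\phi_n$ of $q_n$ satisfies $|m_n(P_{X_n}\phi_n)|\ge\frac12\|m_n\|$. Pick $x_n$ in that set. Then $x$ is thick, and $(P_{X_n}\phi_n)$ is tight at $x$ by \eqref{eq:tail}.
\end{proof}

Short geodesics produce $L$-projections of another kind. Let $\gamma$ be a simple closed geodesic of small length $\ell$ on a surface $Y$. The corresponding annular cover is $\{0<\im\zeta<\pi\}/\ell\bZ$. By the collar theorem \cite{Hub}, the annuli
\[
N_\gamma=\{\ell<\im\zeta<\pi-\ell\}\supset N'_\gamma=\{\sqrt\ell<\im\zeta<\pi-\sqrt\ell\}
\]
embed in $Y$, disjointly for disjoint geodesics. Let $\sigma_\gamma$ be the positive multiple of $1_{N'_\gamma}d\zeta^2$ of norm one. Put $m_\gamma(q)=\int_{N'_\gamma}q(\zeta)\,da(\zeta)$, and let $p_\gamma\in Q(Y)$ be the pushforward of $d\zeta^2/\pi\ell$ from the cover.

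\begin{lemma}\label{lem:collar}
There is a function $\omega(\ell)$, independent of $Y$ and tending to $0$ with $\ell$, such that for $q\in Q(Y)$,
\[
\|p_\gamma-\sigma_\gamma\|\le\omega(\ell),\qquad\|1_{N'_\gamma}q-m_\gamma(q)\sigma_\gamma\|\le\omega(\ell)\int_{N_\gamma}|q| .
\]
If $\gamma_n\subset Y_n$ have lengths with limit $0$, and $m=(m_{\gamma_n})$, $p=(p_{\gamma_n})$, then $\lambda\mapsto\lambda(m)p$ is a minimal $L$-projection on $\cB_Y^*$ of complex rank one.
\end{lemma}

\begin{proof}
The first norm is at most $4\sqrt\ell/\pi$, by computation on the cover. On $N_\gamma$ write $q=\sum a_ke^{2\pi ik\zeta/\ell}d\zeta^2$. Each term has mass at most $\int_{N_\gamma}|q|$ there. By vertical translation, the $k$th term has mass at most $e^{-2\pi|k|(\ell^{-1/2}-1)}\int_{N_\gamma}|q|$ on $N'_\gamma$. The constant term restricts to $m_\gamma(q)\sigma_\gamma$. Summing over $k\neq0$ gives the second estimate.

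It follows that $p(m)=1$ and that $\|\lambda-\lambda(m)p\|+|\lambda(m)|\le\|\lambda\|$ for $\lambda\in\cQ_Y$. By weak-$*$ density this holds on $\cB_Y^*$. The range is a Euclidean plane, so the projection is minimal.
\end{proof}

\section{Structure of spaces versus geometry of surfaces}

We now pass from spaces to surfaces. The first step shows that isometries of the limit spaces respect point evaluations.

\begin{proposition}\label{prop:kernels}
Let $X_n,Y_n$ be non-exceptional with $\inf_n\sys(X_n)>0$, and let $U:\cB_X\to\cB_Y$ be a surjective real linear isometry. Then $\lim\sys(Y_n)>0$. For every thick $x$ there are a thick $y$ and an isometry $\alpha$ of $X^x$ onto $Y^y$ such that
\[
U(\bT e_z)=\bT e_{\alpha(z)},\qquad z\in X^x .
\]
If $U$ is complex linear, then $\alpha$ preserves orientation.
\end{proposition}

\begin{proof}
If $\lim\sys(Y_n)=0$, take $m$ and the rank one projection from Lemma \ref{lem:collar}. By Lemma \ref{lem:thick}(3), $U^{-1}m$ is not annihilated by the range of some $\Pi_x$. Lemma \ref{lem:match}, applied to $U^{-1}$, shows that $Q(X^x)$ has real dimension two. This contradicts Lemmas \ref{lem:thick}(1) and \ref{lem:sep}. So Lemma \ref{lem:thick} applies to $(Y_n)$ as well.

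Given $x$, choose $y$ so that the range of $\Pi_y$ does not annihilate $Ue_x$. By \eqref{eq:ev} and Lemma \ref{lem:match}, $U^*\Pi_y=\Pi_xU^*$. Hence $V=j_x^{-1}U^*j_y$ is a real linear isometry of $Q(Y^y)$ onto $Q(X^x)$. By Lemma \ref{lem:real} and Theorem \ref{thm:M}, it is induced by a conformal or anticonformal map $\alpha$, which is conformal if $U$ is complex linear. Thus for $z\in X^x$ there is a bijection $\tau\mapsto\tau'$ of $\bT$ with $\re\tau e_z(Vp)=\re\tau'e_{\alpha(z)}(p)$ for all $p$. For any $\lambda\in\cB_Y^*$, writing $\Pi_y\lambda=j_yp$, we get from \eqref{eq:ev}
\[
\re\lambda(U(\tau e_z))=\re(U^*\lambda)(\tau e_z)=\re\tau e_z(Vp)=\re\lambda(\tau'e_{\alpha(z)}).
\]
So $U(\tau e_z)=\tau'e_{\alpha(z)}$.
\end{proof}

Each $\alpha$ sees only what lies at bounded distance from one sequence of base points. The point evaluations make these maps compatible, which allows us to assemble them by the usual center of mass construction.

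\begin{proposition}\label{prop:glue}
In the setting of Proposition \ref{prop:kernels}, suppose that $U((m_n))=(U_nm_n)$, where $U_n$ maps the ball of radius $n$ in $Q(X_n)^*$ into $Q(Y_n)^*$. Then for almost all $n$ there are diffeomorphisms $g_n:X_n\to Y_n$ whose distortions have limit $0$. They preserve orientation if $U$ is complex linear.
\end{proposition}

\begin{proof}
We may assume that all the systoles are at least $s>0$. Put $\eta_1=\eta(s,1)$, $t=\eta_1/4$ and $r=\eta(s,t)/2$, so that $t<1/8$ and $r<1/32$.

\emph{A point map.} For $x\in X_n(t)$, consider the Hausdorff distance between $U_n(\bT e_x)$ and $\bT e_y$, as $y$ ranges over the points of $Y_n$ with $\inj(y)\ge r$. Let $F_n(x)$ be a point at which it is within $1/n$ of the infimum. Let $\alpha:X^x\to Y^y$ be as in Proposition \ref{prop:kernels}, and let $z_n\in X_n(t)$ represent $z\in X^x$. Since $\inj(\alpha(z))\ge2r$, the infima for $z_n$ have limit $0$. Lemma \ref{lem:thick}(2) then shows that
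\begin{equation}\label{eq:F}
(F_n(z_n))\text{ represents }\alpha(z).
\end{equation}

\emph{Local isometries.} By a \emph{chart} we mean a ball $B(x,r)$ with $x\in X_n(2t)$, or a cusp $H(3t)$. The balls are embedded and lie in $X_n(t)$. We claim that there are $\delta_n$ with limit $0$ such that, for almost all $n$, every chart $W$ carries a local isometry $\phi_W:W\to Y_n$ with
\begin{equation}\label{eq:close}
d(\phi_W,F_n)\le\delta_n\quad\text{on }W\cap X_n(t).
\end{equation}
It suffices to treat an arbitrary sequence of charts $W_n$, since we may take a nearly worst one for each $n$.

Let $x_n$ be the center of $W_n$, or a point of its boundary horocycle. Let $\pi_n,\pi_n'$ be the coverings defining $X^x,Y^y$, and lift $\alpha$ to an isometry $A$ of $\bD$. By \eqref{eq:F}, $d(\pi_n'Aw,F_n\pi_nw)$ has limit $0$, uniformly over $w$ in a compact set with $\pi_nw\in X_n(t)$. For balls, take $\pi_n'A\pi_n^{-1}$. For cusps, let $\gamma_n$ generate the stabilizer of the horodisc over $W_n$ whose boundary contains $0$. Then $\gamma=\lim\gamma_n$ is parabolic, and $A\gamma A^{-1}=\lim\gamma_n'$ for deck transformations $\gamma_n'$ of $\pi_n'$. Their translation lengths have limit $0$, so by the systole bound almost all of them are parabolic. Parabolic elements with the same parabolic limit are conjugate by automorphisms tending to the identity. Hence there are isometries $A_n$ with limit $A$ such that $A_n\gamma_nA_n^{-1}=\gamma_n'$, and $\pi_n'A_n$ descends to $W_n$. As $W_n\cap X_n(t)$ has bounded diameter, the claim follows. If $U$ is complex linear, all these maps preserve orientation.

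\emph{Gluing.} Take a maximal $r/4$-separated set $\{x_i\}$ in $X_n(2t)$. There is a smooth partition of unity $(\chi_i)$ subordinate to the balls $B(x_i,r/2)$ and the cusps $H(5t/2)$, with multiplicity and gradients bounded in terms of $s$. Let $\phi_i$ be the local isometries of the corresponding charts.

If $z$ lies in more than one support, then $B(z,r/2)$ lies in $X_n(t)$ and in each of the charts involved. By \eqref{eq:close}, and since $\inj\circ F_n\ge r$, the maps $\phi_i$ on this ball lift to isometries of $\bD$ that are within $2\delta_n$ of each other on the lifted ball. Their $C^1$ distances there are thus $O(\delta_n)$. In the hyperboloid model, form the linear combination of these lifts with weights $\chi_i$, rescale it to the hyperboloid, and project to $Y_n$. This operation commutes with isometries, so it defines a smooth map $g_n:X_n\to Y_n$, equal to $\phi_i$ where $\chi_i=1$. Locally $g_n$ is within $O(\delta_n)$ of an isometry in $C^1$. Hence its derivative changes lengths by a factor $1+O(\delta_n)$, and $d(g_n,F_n)=O(\delta_n)$ on $X_n(t)$. Since $X_n$ is complete, $g_n$ is a covering map.

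\emph{Degree.} Take $x_n\in X_n(1)$, and suppose that for almost all $n$ there is $x_n'\ne x_n$ with the same image. By \eqref{eq:F}, $\lim\inj(g_nx_n)\ge\eta_1$. Essential loops at $x_n'$, and paths from $x_n$ to $x_n'$, project to essential loops. Therefore $\lim\inj(x_n')\ge\eta_1$ and $\lim d(x_n,x_n')\ge2\eta_1$. In particular $x_n'\in X_n(t)$ for almost all $n$, and \eqref{eq:F} gives $U(\bT e_x)=U(\bT e_{x'})$. This contradicts Lemma \ref{lem:thick}(2). So almost all $g_n$ are diffeomorphisms.
\end{proof}

We can now collect the comparisons. Write $\tilde\rho_{qc}(X,Y)=\min\{\rho_{qc}(X,Y),\rho_{qc}(X,\overline Y)\}$.

\begin{theorem}\label{thm:main}
Let $X_n$ and $Y_n$ be non-exceptional hyperbolic Riemann surfaces such that $\inf_n\sys(X_n)>0$. The following conditions, as $n\to\infty$, are equivalent.
\begin{enumerate}
\item $\rho_{Lip}(X_n,Y_n)\to0$.
\item $\rho_{qc}(X_n,Y_n)\to0$.
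\item $\rho_{BM}(X_n,Y_n)\to0$.
\end{enumerate}
Furthermore, $\rho_{loc}(X_n,Y_n)\to0$ if and only if $\tilde\rho_{qc}(X_n,Y_n)\to0$.
\end{theorem}

\begin{proof}
We saw $(1)\Rightarrow(2)\Rightarrow(3)$ in Section 3. If (3) holds, normalized adjoints of nearly optimal isomorphisms $Q(Y_n)\to Q(X_n)$ induce a complex linear isometry of $\cB_X$ onto $\cB_Y$. By Proposition \ref{prop:glue}, $\rho_{Lip}(X_n,Y_n)$ has limit $0$ along every free ultrafilter, which is (1).

Suppose that $\rho_{loc}(X_n,Y_n)\to0$. By Subsection \ref{subsec:teich}, there are homeomorphisms $U_n$ between neighborhoods of $0$ in $Q(X_n)^*$ and $Q(Y_n)^*$, fixing $0$, with distortions tending to $0$. After rescaling domain and range, both neighborhoods contain the ball of radius $n$ and $\Lip(U_n^{\pm1})\to1$. The $U_n$ induce a surjective isometry $\cB_X\to\cB_Y$, which is real linear by the Mazur-Ulam theorem. Proposition \ref{prop:glue} gives $\tilde\rho_{qc}(X_n,Y_n)\to0$. The converse holds because $\rho_{loc}\le C\rho_{qc}$, and $T(Y)$ and $T(\overline Y)$ are isometric as pointed spaces.
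\end{proof}

Since both sequences are arbitrary, the theorem is equivalent to the uniform statements given in the introduction. For globally defined maps we are free to move the base point.

\begin{corollary}\label{cor:global}
There is an absolute constant $\varepsilon_0>0$ with the following property. Suppose that $X,Y$ are non-exceptional, that $\sys(X)>0$, and that there is a bijection $f:T(X)\to T(Y)$ of distortion less than $\varepsilon_0$. Then $X$ is quasiconformally equivalent to $Y$ or to $\overline Y$.
\end{corollary}

\begin{proof}
It suffices to find $p\in T(X)$ with $\sys(X_p)\ge1/2$, and to apply Theorem \ref{thm:main} to $X_p$ and $Y_{f(p)}$. The simple closed geodesics of length $\ell<1/2$ have disjoint collars with metric $dt^2+u(t)^2d\theta^2$, where $\theta\in\bR/\bZ$ and $u=\ell\cosh t\le2$. Replace each part $\{u\le1\}$ by the cylinder with $u=\frac12\cosh ct\le1$, where $c^2=\frac43(1-\ell^2)\ge1$. The derivatives of $u$ match at the seams, so we obtain a $C^{1,1}$ metric of curvature at most $-1$. Since $\ell\ge\sys(X)$, its conformal structure defines a point $p\in T(X)$.

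Consider a closed curve of length less than $1/2$ in the new metric. If it meets a new cylinder, it cannot cross the band $\{1\le u\le2\}$, whose width is at least $\log2$. It is then contractible, as $u\ge1/2$. Otherwise it is a curve in $X$ avoiding the removed parts. If it were homotopic to a closed geodesic, its lift to the annular cover would lie in $\{u\ge1\}$ and have length at least $1$. So in all cases the curve is contractible or peripheral. By the Ahlfors-Schwarz lemma, the hyperbolic metric of $X_p$ dominates the new metric. Thus $\sys(X_p)\ge1/2$.
\end{proof}

For exact isometries the systole plays no role.

\begin{theorem}\label{thm:isom}
Let $X,Y$ be any non-exceptional hyperbolic Riemann surfaces. Every isometry $f$ of $T(X)$ onto $T(Y)$ is holomorphic or antiholomorphic, and is induced by a quasiconformal homeomorphism between $X$ and $Y$ or between $X$ and $\overline Y$.
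\end{theorem}

\begin{proof}
We work in the Bers embeddings. By Subsection \ref{subsec:teich}, Lemma \ref{lem:mid} applies to nearby points $a,b$, with the norms $\|\cdot\|_a$ and $\|\cdot\|_{f(a)}$ and with $\varepsilon=C\|a-b\|$. So, locally uniformly,
\begin{equation}\label{eq:second}
\|f(a)+f(b)-2f((a+b)/2)\|\le C\|a-b\|^2 .
\end{equation}
It follows that $D_av=\lim_{k\to\infty}2^k(f(a+2^{-k}v)-f(a))$ exists, and that
\[
\|f(a+v)-f(a)-D_av\|\le C\|v\|^2
\]
for small $v$. The map $D_a$ is additive by \eqref{eq:second}, and Lipschitz, hence real linear. As the remainder is locally uniform, $f$ is $C^1$. The same holds for $f^{-1}$. Thus $D_a$ is a real linear isometry of $Q(X_a)^*$ onto $Q(Y_{f(a)})^*$.

Apply Lemma \ref{lem:L} to the constant sequences $X_a$ and $Y_{f(a)}$, with constant base points $x$ and $y$. Then $j_x$ and $j_y$ are the embeddings as constant sequences. Let $U$ be the ultrapower of $D_a$. By Lemma \ref{lem:sep}, $D_ae_x$ is a nonzero functional on $Q(Y_{f(a)})$, so $Ue_x$ is not annihilated by the range of $\Pi_y$. By Lemma \ref{lem:match}, $V=j_x^{-1}U^*j_y$ is a real linear isometry of $Q(Y_{f(a)})$ onto $Q(X_a)$, and $D_a=V^*$. By Lemma \ref{lem:real}, $D_a$ is complex linear or conjugate linear. Since $D_a$ is continuous in $a$ and $T(X)$ is connected, the same alternative holds everywhere. Theorem \ref{thm:M}, applied to $Y$ or $\overline Y$, completes the proof.
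\end{proof}

\section{Examples}

We end with examples showing that the hypotheses of Theorem \ref{thm:main} are needed. The first shows that the question of Fletcher and Markovic has a negative answer if the constant is required to be absolute.

\begin{example}\label{ex:pinch}
Let $X$ be obtained by gluing finitely or infinitely many pairs of pants along all their geodesic boundaries, cusps being allowed. Suppose that the set $G$ of gluing geodesics is nonempty and that their lengths $\ell_\gamma$ are at most $\ell$. We claim that the contraction
\[
M:Q(X)\to\ell^1(G),\qquad Mq=(m_\gamma(q))_{\gamma\in G},
\]
is an isomorphism whose distortion tends to $0$ with $\ell$, uniformly in $X$.

By Lemma \ref{lem:collar}, the vectors $Mp_\gamma$ are uniformly close to the unit vector basis, so $M$ is onto for small $\ell$. By the same lemma, it remains to show that the mass of $q$ outside $\bigcup N'_\gamma$ is $o(1)\|q\|$. Fix a pair of pants $\Sigma$, and normalize $q$ to have mass one on the union of $\Sigma$ and the adjacent collars $N_\gamma$. Fix a large $R$. The cusps $H(1/R)$ carry mass $O(e^{-2\pi R})$, by \eqref{eq:cusp}. The bands $\{R\ell_\gamma<\im\zeta<\pi-R\ell_\gamma\}\setminus N'_\gamma$ carry mass $O(\sqrt\ell+e^{-2\pi R})$, by the Fourier expansion in Lemma \ref{lem:collar}. As $\ell\to0$, the rest of $\Sigma\setminus\bigcup N'_\gamma$ converges to a compact subset of the thrice punctured sphere, which has no nonzero integrable holomorphic quadratic differential. By normal families, the mass there tends to $0$ uniformly. Summing over $\Sigma$ counts each collar at most twice, and proves the claim.

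Consequently $\rho_{BM}(X,Y)$ can be arbitrarily small with $X$ closed of genus three and $Y$ a sphere with nine punctures, since both have $|G|=6$. It can also be arbitrarily small with $X$ planar and $Y$ of infinite genus. Finally, take the same infinite gluing pattern twice, with all lengths equal to $\ell$ in $X$ and with lengths tending to $0$ in $Y$. These surfaces are homeomorphic but not quasiconformally equivalent, because quasiconformal maps change the lengths of closed geodesics by a bounded factor.
\end{example}

\begin{example}
Exceptional surfaces must be excluded, for the classical reason. A closed surface of genus two is a double cover of the sphere branched at six points, and pullback is a multiple of an isometry from the space of the six times punctured sphere onto its own. Mirror images must be allowed in the nonlinear statements: $\rho_{loc}(X,\overline X)=0$ always, while $\rho_{qc}(X,\overline X)>0$ for a closed surface with no anticonformal automorphism.
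\end{example}

\begin{example}
Since $\sys(\bD)=\infty$, and a surface quasiconformally equivalent to $\bD$ is conformally equivalent to it, Theorem \ref{thm:main} gives an absolute $\varepsilon>0$ such that $\rho_{BM}(\bD,Y)\ge\varepsilon$ for every other surface $Y$. On the other hand, $\rho_{BM}(\bD,Y)<\infty$ for every $Y$ of infinite analytic type, by \cite{Fle}. So smallness of the distance cannot be replaced by finiteness. We do not know whether the same is true in Corollary \ref{cor:global}.
\end{example}

\end{document}
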